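\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sh}{\mathrm s}
\newcommand{\ct}{\mathrm c}
\newcommand{\dep}{\mathsf d}
\newcommand{\wt}{\widetilde}
\newcommand{\Dc}{\Delta^{\mathrm{cyl}}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\rg}{\mathrm{rg}}

\title{The exact order of the mixing rate of planar Fortuin--Kasteleyn percolation}
\author{Claude}
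\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The mixing rate $\Delta(R)$ of critical planar Fortuin--Kasteleyn (FK) percolation measures the effect on one edge of boundary conditions at distance $R$. Liu, Wu and Zhuang (2025) proved that $\Delta(R)=R^{1-3\kappa/8+o(1)}$ if the interfaces converge to $\mathrm{CLE}_\kappa$, and this estimate has since been made unconditional. We determine $\Delta(R)$ up to multiplicative constants for every cluster weight $q\in(1,4]$. It is of order $R^{1-3\kappa/8}$ for $q<4$, and of order $R^{-1/2}(\log R)^{-3/4}$ for $q=4$. As a consequence we obtain the exact order of the correlation length and, for $q>2$, of the specific heat, including the logarithmic corrections predicted in 1980 for the four-state Potts model. The proof uses no scaling limit. It is based on an exact formula for a mixing rate on the cylinder, which we derive from the Bethe ansatz for the antiperiodic XXZ chain.
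\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Near-critical FK percolation and the mixing rate}

FK percolation is a random subgraph model with an edge weight $p$ and a cluster weight $q$. It contains Bernoulli percolation and the graphical representations of the Ising and Potts models. On $\Z^2$ with $q\in[1,4]$, it has a continuous phase transition at $p_c=\sqrt q/(1+\sqrt q)$ \cite{BDC12,DCST17}. We work at $p=p_c$ unless stated otherwise, and for $q\in(0,4]$ we write
\[
\sqrt q=2\cos\gamma,\qquad \gamma\in[0,\tfrac\pi2),\qquad \kappa=\frac{4\pi}{\pi-\gamma}=\frac{4\pi}{\arccos(-\sqrt q/2)}.
\]

Let $\phi^1_{\Lambda_R}$ and $\phi^0_{\Lambda_R}$ be the wired and free measures on $\Lambda_R=[-R,R]^2\cap\Z^2$, and let $e$ be an edge at the origin. Duminil-Copin and Manolescu \cite{DCM22} introduced the \emph{mixing rate}
\[
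\Delta(R)=\phi^1_{\Lambda_R}[\omega_e]-\phi^0_{\Lambda_R}[\omega_e],
\]
and its two-scale version $\Delta(r,R)$, in which $\omega_e$ is replaced by the indicator of a horizontal open crossing of $\Lambda_r$. For $q\in(1,4]$ they showed that $\Delta$ determines the correlation length and the specific heat near $p_c$, up to constants.

Liu, Wu and Zhuang \cite[Theorem 1.1]{LWZ25} proved that
\begin{equation}\label{eq:known}
\Delta(R)=R^{-\iota+o(1)},\qquad \iota=\frac{3\kappa}{8}-1,
\end{equation}
assuming that the interfaces converge to the conformal loop ensemble $\mathrm{CLE}_\kappa$. This assumption is no longer needed. The case $q=4$ was treated in \cite{CDCH26}, using the convergence of the six-vertex height function to the Gaussian free field \cite{DCKLM26}. For $q\in(1,4)$, Pei \cite{Pei26} deduced \eqref{eq:known} from the continuum estimate of \cite{LWZ25} and the whole-plane loop convergence of \cite{OAI26a}.

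These arguments pass through a scaling limit, which does not see subpolynomial factors. Such a factor is expected at $q=4$, where renormalization group calculations predict logarithmic corrections \cite{NS80,CNS80}. Our main result identifies the $o(1)$ term in \eqref{eq:known} for all $q\in(1,4]$. Set
\[
\Phi_q(R)=\begin{cases}R^{1-3\kappa/8}&\text{if }q<4,\\ R^{-1/2}(\log R)^{-3/4}&\text{if }q=4.\end{cases}
\]

\begin{theorem}\label{thm:main}
For every $q\in(1,4]$ there are constants $0<c<C$ such that, for all $R\ge2$,
\[
c\,\Phi_q(R)\le\Delta(R)\le C\,\Phi_q(R).
\]
\end{theorem}

Let $\xi(p)$ be the correlation length and $f(p)$ the free energy. By \cite[Theorems 1.3 and 1.6(ii), Section 1.4]{DCM22}, we have $\Delta(r)\Delta(r,R)\asymp\Delta(R)$ and $\xi(p)^2\Delta(\xi(p))\asymp|p-p_c|^{-1}$ as $p\to p_c$. Moreover $|f''(p)|\asymp\sum_{\ell\le\xi(p)}\ell\Delta(\ell)^2$ when this sum diverges. Theorem~\ref{thm:main} therefore gives the following.

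\begin{corollary}\label{cor:thermal}
Let $q\in(1,4]$, $\nu=\frac{8}{3(8-\kappa)}$ and $t=|p-p_c|$. Then $\Delta(r,R)\asymp\Phi_q(R)/\Phi_q(r)$ for $2\le r<R$, and as $p\to p_c$,
\begin{align*}
\xi(p)&\asymp t^{-\nu}\quad(1<q<4),& |f''(p)|&\asymp t^{2\nu-2}\quad(2<q<4),\\
\xi(p)&\asymp t^{-2/3}|\log t|^{1/2}\quad(q=4),& |f''(p)|&\asymp t^{-2/3}|\log t|^{-1}\quad(q=4).
\end{align*}
\end{corollary}

The second line is the prediction of \cite{NS80,CNS80}. To our knowledge, estimates of this precision for $\Delta$ were previously available only for the Ising model, $q=2$. The closest result of comparable precision for general $q$ is \cite{OAI26b}, where a pure power of the mesh is shown to normalize the length of an interface for $q\in[1,4)$. That result concerns a different observable and is not used here.

\subsection{Mixing rate on the cylinder}\label{subsec:cyl}

Give the vertex $v\in\Z^2$ the height $v_2-v_1$. For $n\ge2$ and even $M$, consider the part of $\Z^2/(n,n)\Z$ between the heights $-M$ and $M$. Let $\phi_{n,M}$ be the FK measure on this cylinder in which the top is wired and, separately, the bottom is wired. Let $\mathcal A$ be the event that an open path joins the top to the bottom. We define
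\[
\Dc(n)=\lim_{M\to\infty}\big(2\phi_{n,M}[\omega_e\mid\mathcal A]-1\big).
\]
The limit exists by Lemma~\ref{lem:loop}. By duality, $\Dc(n)$ compares the edge intensities of two infinite cylinders, one spanned by a primal cluster and the other by a dual cluster. We determine its order for all $q\in(0,4]$, including $q<1$, where the FKG inequality fails and $p_c$ denotes the self-dual point.

\begin{theorem}\label{thm:cyl}
For every $q\in(0,4]$ we have $\Dc(n)\asymp\Phi_q(n)$ for $n\ge2$.
\end{theorem}

Theorem~\ref{thm:cyl} is deduced from an exact formula. Put $N=2n$ and
\[
\sh(z)=\frac{\sinh\gamma z}{\gamma},\qquad \theta_m(t)=2\arctan\big(\cot(\tfrac{m\gamma}2)\tanh\gamma t\big)\quad(m=1,2),\qquad k=\theta_2'.
\]
At $\gamma=0$, all expressions are understood as limits, so that $\sh(z)=z$ and $\theta_m(t)=2\arctan(2t/m)$. For $x\in\R^n$ let $\wt x_j=-x_{n+1-j}$ and
\[
Q_x(z)=\prod_{j=1}^n\sh(z-x_j),\qquad Q=Q_x,\qquad \wt Q=Q_{\wt x},\qquad Z(t)=N\theta_1(t)-\sum_{j=1}^n\theta_2(t-x_j).
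\]

\begin{definition}\label{def:adm}
We call $x\in\R^n$ \emph{admissible} if
\begin{gather}
Z(x_j)=2\pi(j-\tfrac n2)\quad\text{for }1\le j\le n,\label{eq:bethe}\\
\wt x_1<x_1<\wt x_2<x_2<\dots<\wt x_n<x_n,\label{eq:interlace}\\
Q(z+\tfrac i2)\wt Q(z-\tfrac i2)+Q(z-\tfrac i2)\wt Q(z+\tfrac i2)=2\,\sh(z)^N\quad\text{for all }z\in\mathbb C.\label{eq:wronsk}
\end{gather}
\end{definition}

Let $r_j=\wt Q(x_j)/Q'(x_j)$. Let $G^\pm$ be the $n\times n$ matrices $G^\pm_{jl}=Z'(x_j)\delta_{jl}\pm k(x_j-x_l)$, and let $G^-_\circ$ be $G^-$ with its last row and column removed.

\begin{theorem}\label{thm:formula}
For every $q\in(0,4]$ and $n\ge2$ there is an admissible $x$ such that
\begin{equation}\label{eq:formula}
\Dc(n)=\frac{8\sin\gamma}{\gamma\,(2+\sqrt q)}\cdot\frac{\det G^-_\circ}{r_n^2\,\det G^+}>0 .
\end{equation}
\end{theorem}

\begin{remark}
For $q=4$ and $n=2$ one finds $x\approx(-0.084,0.702)$, and the right-hand side of \eqref{eq:formula} is approximately $0.2927$. Direct diagonalization gives $\Dc(2)=(5+3\sqrt5)/40\approx0.2927$.
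\end{remark}

\subsection{Comparison of mixing rates between the box and the cylinder}

The link between the two geometries is the following.

\begin{proposition}\label{prop:compare}
For $q\in(1,4]$ and all sufficiently large $R$, we have $\Dc(100R)\asymp\Delta(R)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:cyl} and Proposition~\ref{prop:compare}]
For large $R$ we have $\Delta(R)\asymp\Phi_q(100R)\asymp\Phi_q(R)$. Since $\Delta$ is nonincreasing and at most $1$, the remaining values of $R$ only affect the constants.
\end{proof}

\subsection{Proof overview}

In Section~\ref{sec:fk} we prove Proposition~\ref{prop:compare}. Conditioning on $\mathcal A$ acts on the edge $e$ like wiring two distant boundary arcs together, and the effect of such a wiring was estimated in \cite{DCM22}.

In Section~\ref{sec:bethe} we prove Theorem~\ref{thm:formula}. On $\mathcal A$, non-contractible interfaces are forbidden. The corresponding XXZ chain is antiperiodic and has exactly two ground states, with Bethe roots $x$ and $\wt x$. We express $\Dc$ through the matrix element of a spin between these states. The two states are tied by the quantum Wronskian \eqref{eq:wronsk}. The key observation is that this reduces Slavnov's determinant to a minor of $G^-$, which is conjugate to the Laplacian of a network with positive conductances.

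In Section~\ref{sec:asymp} we estimate \eqref{eq:formula} for $q<4$. The roots fill an interval of length $\frac2\pi\log N+O(1)$. Positivity lets us compare both determinants, up to constants, with Wiener--Hopf determinants on this interval. These comparisons also hold at $q=4$, which we finish in Section~\ref{sec:four}. There $r_n^{-2}$ contributes $(\log N)^{-1}$, and the determinants contribute $N^{-1/2}(\log N)^{1/4}$.

Several steps adapt known ideas. Exact integrability was suggested in \cite{DCM22} as a route to the thermal exponents. The passage from loops to spins is due to \cite{BKW76}; see \cite{MDSA13} for its periodic form. Continuation of Bethe roots in the anisotropy goes back to \cite{YY66}; see also \cite{Koz18,DCKK22}. Quantum Wronskians appear in \cite{BLZ97}, and equations such as \eqref{eq:Z} in \cite{dVW85}. Differentiating in the twist and extracting a Cauchy determinant follow \cite{KKMST09}. That paper treats a nonzero magnetic field, for which the roots stay in a bounded interval.

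\subsection{Outlook}

\begin{itemize}
\item We expect $\Delta(R)/\Phi_q(R)$ to converge, but we do not prove this. It would require the limit of the roots near their two endpoints, and a ratio limit theorem in place of Proposition~\ref{prop:compare}.
\item For $q\in(1,2)$ the specific heat is bounded. Our results do not determine its singular part, which is the subject of \cite[Question 1]{DCM22}.
\end{itemize}

\noindent\textbf{Notation.} The constants $c,C>0$, and those implicit in $\asymp$ and $O(\cdot)$, depend only on $q$ unless stated otherwise. The Fourier transform is $\widehat g(w)=\int g(t)e^{-iwt}\dd t$.

\section{FK percolation and the two mixing rates}\label{sec:fk}

In this section $q\in(1,4]$. We collect the inputs in Section~\ref{subsec:basic} and prove Proposition~\ref{prop:compare} in Section~\ref{subsec:compare}.

\subsection{FK percolation: basic properties and flower domains}\label{subsec:basic}

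A boundary condition $\xi$ on a finite graph is a partition of its boundary vertices. The critical measure $\phi^\xi$ gives $\omega$ a weight proportional to $\sqrt q^{\,|\omega|}q^{\#\text{clusters of }\omega^\xi}$. Here $|\omega|$ is the number of open edges, and $\omega^\xi$ is $\omega$ with each class of $\xi$ contracted. We use the FKG inequality, monotonicity in $\xi$, the domain Markov property and finite energy \cite{Gri06}.

We also use the RSW estimates of \cite{DCST17}. A rectangle of bounded aspect ratio, whose distance to the boundary is comparable to its size, is crossed by an open path with probability at least $c$, uniformly in $\xi$. The same holds for dual-open paths. The unique infinite-volume measure is self-dual, so $\phi^0_{\Lambda_R}[\omega_e]\le\frac12\le\phi^1_{\Lambda_R}[\omega_e]$.

\begin{lemma}\label{lem:cov}
\begin{enumerate}
\item[(a)] Let $\xi'$ be obtained from $\xi$ by merging two classes, and let $\mathcal W$ be the event that these classes are connected in $\omega^\xi$. Then
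\[
\tfrac{q-1}{q}\Cov^\xi(\omega_e,\1_{\mathcal W})\le\phi^{\xi'}[\omega_e]-\phi^\xi[\omega_e]\le(q-1)\Cov^\xi(\omega_e,\1_{\mathcal W}).
\]
\item[(b)] Reveal edges one at a time, by any adaptive rule, up to a stopping time, and let $\mathcal G$ be the revealed information. For increasing $g_1,g_2$ we have $\Cov^\xi(g_1,g_2)\ge\phi^\xi[\Cov^\xi(g_1,g_2\mid\mathcal G)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the density of $\phi^{\xi'}$ with respect to $\phi^\xi$ is proportional to $1+(q-1)\1_{\mathcal W}$. For (b), the conditional expectations of $g_1$ and $g_2$ both increase when an edge is found open and both decrease otherwise. These two martingales therefore have nonnegative covariance at the stopping time.
\end{proof}

We recall some terminology from \cite{DCM22}. An \emph{inner flower domain} on $\Lambda_R$ is a finite simply connected domain containing $\Lambda_R$, whose boundary is cut by points of $\partial\Lambda_R$ into arcs called \emph{petals}. The petals are alternately primal and dual. An \emph{outer flower domain} is defined in the same way, but contains the exterior of $\Lambda_R$. Such a domain is \emph{well separated} if the cutting points are at mutual distance greater than $R/2$.

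A boundary condition is \emph{coherent} if each primal petal is wired and all other boundary vertices are free. A pair $(\xi,\xi')$ is \emph{boosting} if there are coherent $\xi_1,\xi_2$ with $\xi\le\xi_1\le\xi_2\le\xi'$ such that two primal petals are wired together in $\xi_2$ but not in $\xi_1$.

Part (i) of the next theorem is \cite[Theorems 4.1 and 4.9]{DCM22}, in the form stated in \cite[Theorem 2.5]{LWZ25}. Part (ii) is the lemma on double four-petal flower domains in \cite[Section 3]{DCM22}.

\begin{theorem}[\cite{DCM22}]\label{thm:DCM}
\begin{enumerate}
\item[(i)] Let $4r<R$, and let $(\xi,\xi')$ be a boosting pair on a well-separated inner flower domain $\mathcal F$ on $\Lambda_R$. There is an increasing coupling of $\phi^\xi_{\mathcal F}$ and $\phi^{\xi'}_{\mathcal F}$, built by exploring $\mathcal F\setminus\Lambda_r$, with the following property. With probability at least $c\Delta(r,R)$, the exploration stops with an unexplored region that is a well-separated inner flower domain on $\Lambda_r$, carrying a boosting pair of induced boundary conditions.
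\item[(ii)] For large $R$ there is an exploration of the annulus between $\Lambda_R$ and $\Lambda_{2R}$ that has the following outcome with probability at least $c$, uniformly in the boundary condition on $\Lambda_{4R}$. The unexplored edges form well-separated flower domains $\mathcal F^{\rm in}$ on $\Lambda_R$ and $\mathcal F^{\rm out}$ on $\Lambda_{2R}$, with four petals each and coherent induced boundary conditions. In the explored region, the petal $P^{\rm in}_j$ is joined to $P^{\rm out}_j$ by an open path for $j=1,3$, and by a dual-open path for $j=2,4$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:boost}
In the setting of Theorem~\ref{thm:DCM}(i) with $R$ large, $\phi^{\xi'}_{\mathcal F}[\omega_e]-\phi^\xi_{\mathcal F}[\omega_e]\ge c\Delta(R)$.
\end{lemma}

\begin{proof}
Fix a large constant $r$, so that $\Delta(r,R)\asymp\Delta(R)$. By Theorem~\ref{thm:DCM}(i) and monotonicity, it suffices to bound the difference below by a constant for a boosting pair on a well-separated flower domain on $\Lambda_r$.

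Let $P,P'$ be primal petals that are wired together in $\xi_2$ but not in $\xi_1$. Apply Lemma~\ref{lem:cov}(a), and then (b) with all edges except $e$ revealed. This shows that the difference is at least $c\,\phi^{\xi_1}[e\text{ is pivotal for }P\leftrightarrow P']$. Each component of the domain outside $\Lambda_r$ borders a single petal. Hence $e$ is pivotal if all edges meeting $\Lambda_r$ are closed, except for two disjoint paths from the ends of $e$ to $P$ and $P'$. By finite energy, this has probability at least $c$.
\end{proof}

\subsection{From the cylinder to the box: proof of Proposition~\ref{prop:compare}}\label{subsec:compare}

Let $n=100R$, let $M>n$, and write $\phi=\phi_{n,M}$. The dual of $\phi$ is the free measure on a shifted copy of the cylinder. Monotonicity in the boundary condition therefore gives
\begin{equation}\label{eq:half}
\phi[\omega_e]\ge\tfrac12 .
\end{equation}

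\begin{proof}[Proof of the upper bound]
Condition on the edges outside $\Lambda_R$, and let $\xi$ be the induced boundary condition. Either $\mathcal A$ is now determined, or it is the event that two classes of $\xi$ are connected. Let $\mathcal A^+$ be the event that $\mathcal A$ occurs once all edges of $\Lambda_R$ are opened. By Lemma~\ref{lem:cov}(a),
\[
\phi^\xi_{\Lambda_R}\big[(\omega_e-\tfrac12)\1_{\mathcal A}\big]=\Cov^\xi(\omega_e,\1_{\mathcal A})+\big(\phi^\xi_{\Lambda_R}[\omega_e]-\tfrac12\big)\phi^\xi_{\Lambda_R}[\mathcal A]\le\big(\tfrac q{q-1}+1\big)\Delta(R)\1_{\mathcal A^+}.
\]
If $\mathcal A^+$ occurs and an open circuit in $\Lambda_{2R}$ surrounds $\Lambda_R$, then $\mathcal A$ occurs. So $\phi[\mathcal A]\ge c\,\phi[\mathcal A^+]$ by FKG and RSW. Averaging gives $\phi[\omega_e\mid\mathcal A]-\frac12\le C\Delta(R)$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Run the exploration of Theorem~\ref{thm:DCM}(ii). If it succeeds, reveal all edges outside $\mathcal F^{\rm in}$. Let $\mathcal S$ be the event that it succeeds and that, outside $\mathcal F^{\rm in}$, the petal $P_1^{\rm in}$ is joined to the top, $P_3^{\rm in}$ is joined to the bottom, and these two petals are not joined to each other.

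On $\mathcal S$, the event $\mathcal A$ becomes $\{P_1^{\rm in}\leftrightarrow P_3^{\rm in}\text{ in }\mathcal F^{\rm in}\}$. By Lemmas~\ref{lem:cov}(a) and~\ref{lem:boost}, the conditional covariance of $\omega_e$ and $\1_{\mathcal A}$ is then at least $c\Delta(R)$. Off $\mathcal S$ it is nonnegative. Lemma~\ref{lem:cov}(b) and \eqref{eq:half} give
\[
\phi[\omega_e\mid\mathcal A]-\tfrac12\ge c\,\Delta(R)\,\phi[\mathcal S]/\phi[\mathcal A].
\]
It remains to prove that $\phi[\mathcal S]\ge c\,\phi[\mathcal A]$.

Let $\mathcal B\supset\mathcal A$ be the event that the top is joined to height $20R$ and the bottom is joined to height $-20R$. Let $\mathcal B^*$ be the event that each of the two bands of heights $\pm(10R,20R)$ contains a non-contractible dual-open circuit. For any conditioning on edges with heights in $[-10R,10R]$, we have
\begin{equation}\label{eq:mix}
\phi[\mathcal B\mid\cdot\,]\ge\phi[\mathcal B\mid\mathcal B^*]\ge\phi[\mathcal B\cap\mathcal B^*]\ge c\,\phi[\mathcal B].
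\end{equation}
The first inequality is monotonicity in the boundary condition, and the last is RSW.

Condition on the success of the exploration, which has probability at least $c$. The four outer petals are well separated, so we can choose three corridors of width $cR$, at mutual distance $cR$, as follows. The first runs from $P_2^{\rm out}$ around the back of the cylinder to $P_4^{\rm out}$, at heights in $[-10R,10R]$. The second runs from $P_1^{\rm out}$ to height $30R$, and the third from $P_3^{\rm out}$ to height $-30R$.

The only petals met by a corridor are those at its ends, and they have the type of the path we need in it. By RSW and monotonicity, the first corridor thus contains a dual-open path from $P_2^{\rm out}$ to $P_4^{\rm out}$ with probability at least $c$. Condition also on the edges of this corridor. With probability at least $c$, the other two corridors are crossed by open paths and both bands $\pm[20R,30R]$ contain non-contractible open circuits. This event is increasing. By FKG and \eqref{eq:mix}, it occurs together with $\mathcal B$ with probability at least $c\,\phi[\mathcal A]$. All these events together imply $\mathcal S$.
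\end{proof}

\section{Proof of Theorem~\ref{thm:formula} via the Bethe ansatz}\label{sec:bethe}

We rewrite $\Dc$ in terms of a loop Hamiltonian in Section~\ref{subsec:loop} and pass to spins in Section~\ref{subsec:xxz}. We identify the ground states in Section~\ref{subsec:roots} and compute the required matrix element in Section~\ref{subsec:ff}. Throughout this section $n\ge2$ is fixed, and $\gamma\in(0,\pi/2)$ unless stated otherwise.

\subsection{The loop transfer matrix}\label{subsec:loop}

In the coordinates $(v_1+v_2,v_2-v_1)$, the cylinder is tiled by rows of $N$ unit squares, whose corners are alternately primal and dual vertices. Tile $j$ of a row lies between the abscissas $j-1$ and $j$. Each tile has exactly one open diagonal, either primal or dual. Give the tile the sign $+$ if this diagonal runs from southwest to northeast, and $-$ otherwise.

Draw in each tile the two interface arcs parallel to its open diagonal, and close the interfaces around the dual vertices of the top and bottom. By Euler's formula, a configuration has weight proportional to $\sqrt q^{\,\#\text{loops}}$. The event $\mathcal A$ says that no loop is non-contractible. From now on we therefore give weight $\sqrt q$ to contractible loops and weight $0$ to non-contractible loops.

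A \emph{pattern} is a non-crossing pairing of the boundary points $\Z/N\Z$ of a punctured disk. We write an arc as $(a,b)$ if it separates the cyclic interval from $a$ to $b$ from the puncture. The set of starting points $a$ determines the pattern and can be any set of $n$ points.

Gap $j$ lies between the points $j$ and $j+1$. The gaps adjacent to the punctured face all have the same parity. Let $\mathcal V_0$ and $\mathcal V_1$ be the spans of the patterns for which this parity is even and odd, respectively. The pattern $\mathsf p_0=\{(1,2),(3,4),\dots\}$ lies in $\mathcal V_0$.

The Temperley--Lieb generator $E_j$ joins the strands ending at $j$ and $j+1$, and creates the arc $(j,j+1)$. It preserves $\mathcal V_0$ and $\mathcal V_1$, because non-contractible loops have weight $0$. Let $H=\sum_{j=1}^NE_j$.

The nonnegative matrix $H$ is irreducible on $\mathcal V_0$. Indeed, $E_1E_3\cdots E_{N-1}$ maps every pattern of $\mathcal V_0$ to a positive multiple of $\mathsf p_0$. Conversely, let $\mathsf p\ne\mathsf p_0$ be a pattern of $\mathcal V_0$, and let $(a,b)$ be a shortest arc with $b\neq a+1$. Then $(a+1,a+2)$ is also an arc. Replacing these two arcs by $(a,a+1)$ and $(a+2,b)$ gives a pattern $\mathsf p'$ of smaller total length with $E_{a+1}\mathsf p'=\mathsf p$. By induction, $\mathsf p$ is reached from $\mathsf p_0$.

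Let $H_{\max}$ be the Perron--Frobenius eigenvalue on $\mathcal V_0$, with right and left eigenvectors $v$ and $v^*$ normalized by $v^*v=1$. Put $\mathsf e_j=v^*E_jv$, which depends only on the parity of $j$. Rotation by one step gives the corresponding eigenvectors $v_1,v_1^*$ on $\mathcal V_1$, and $v_1^*E_jv_1=\mathsf e_{j+1}$.

\begin{lemma}\label{lem:loop}
For $q\in(0,4]$, the limit $\Dc(n)$ exists and equals $(\mathsf e_1-\mathsf e_2)/(2+\sqrt q)$. In particular it is continuous in $q$.
\end{lemma}

\begin{proof}
Let $T$ be the operator that adds one row of tiles, summed over their signs. It exchanges $\mathcal V_0$ and $\mathcal V_1$. Let $T_j$ be the same sum weighted by the sign of tile $j$. We claim the following form of Sutherland's identity \cite{Sut70}:
\begin{equation}\label{eq:suth}
E_jT-TE_j=(1+\tfrac{\sqrt q}2)(T_{j+1}-T_j).
\end{equation}
Consider the tiles $j$ and $j+1$. Let $\mathsf o$ be the diagram that joins their left end to their right end, their two top ends to each other, and their two bottom ends to each other. Placing $E_j$ on top of the configurations $(++)$, $(--)$, $(-+)$, $(+-)$ gives $(-+)$, $(-+)$, $\sqrt q\,(-+)$, $\mathsf o$, respectively. The sum is $(2+\sqrt q)(-+)+\mathsf o$. Placing $E_j$ underneath gives $(2+\sqrt q)(+-)+\mathsf o$. On the other hand, $T_{j+1}-T_j$ corresponds to $2(-+)-2(+-)$. This proves \eqref{eq:suth}.

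Summing over $j$ shows that $T$ commutes with $H$. Hence $Tv=\tau v_1$ and $v_1^*T=\tau v^*$ for some $\tau>0$. A row of equal signs is a rotation by one step, and changing one sign composes the rotation with a generator. So $T^2\ge1+H$ entrywise, and $T^2$ is primitive on $\mathcal V_0$ and on $\mathcal V_1$.

The bottom of the cylinder gives the pattern $\mathsf p_0$, and the top gives a positive linear form on $\mathcal V_0$. By the Perron--Frobenius theorem, the mean sign of tile $j$ in the row above the origin therefore tends to $v_1^*T_jv/\tau$ as $M\to\infty$. Tile $1$ has sign $+$ when its primal edge is open, and tile $2$ has sign $+$ when its primal edge is closed. By symmetry both edges have the same intensity as $e$. Evaluating \eqref{eq:suth} for $j=1$ between $v_1^*$ and $v$ gives $\mathsf e_2-\mathsf e_1=-(2+\sqrt q)\Dc(n)$.
\end{proof}

\subsection{Preliminaries on the XXZ chain}\label{subsec:xxz}

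Consider the subspace of $(\mathbb C^2)^{\otimes N}$ with $n$ down spins. For a parameter $z\neq0$, put $z_N=z$ and $z_j=1$ for $j<N$, and let
\begin{equation}\label{eq:TL}
\mathcal E_j=z_j^2\sigma_j^+\sigma_{j+1}^-+z_j^{-2}\sigma_j^-\sigma_{j+1}^++\tfrac{\cos\gamma}2(1-\sigma_j^z\sigma_{j+1}^z)+\tfrac{i\sin\gamma}2(\sigma_j^z-\sigma_{j+1}^z).
\end{equation}
Let $\mathcal I$ map a pattern to the tensor product, over its arcs $(a,b)$, of $w|{\uparrow_a\downarrow_b}\rangle+w^{-1}|{\downarrow_a\uparrow_b}\rangle$. Here $w=ze^{i\gamma/2}$ if the arc passes over gap $N$, and $w=e^{i\gamma/2}$ otherwise. Applying $\mathcal E_j$ to the one or two arcs that end at $j$ and $j+1$ shows that $\mathcal E_j\mathcal I=\mathcal IE_j$, provided non-contractible loops have weight $z+z^{-1}$ \cite{BKW76,MDSA13}. Our case is $z=i$, for which $\mathsf H=\sum_j\mathcal E_j$ is a real symmetric matrix.

\begin{lemma}\label{lem:double}
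For $z=i$, the largest eigenvalue of $\mathsf H$ is $H_{\max}$, and its eigenspace $\mathcal U$ has dimension two.
\end{lemma}

\begin{proof}
For $z>0$, multiply the row of $\mathcal I$ indexed by $\sigma\in\{\pm1\}^N$ by $z^{-\sum_jj\sigma_j/N}$. An arc of length $\ell$ then carries the factors $z^{\pm\ell/N}$. As $z\to\infty$, each column has a single dominant entry, in the row whose up spins are the starting points of the arcs. These rows are distinct and exhaust all rows, so $\mathcal I$ is invertible for large $z$.

The characteristic polynomials of $H$ and $\mathsf H$ thus agree for large $z$, and hence for all $z\ne0$. At $z=i$, the eigenvalue $H_{\max}$ is simple on each of $\mathcal V_0$ and $\mathcal V_1$.
\end{proof}

From now on the parameter in \eqref{eq:TL} equals $i$, and $z$ denotes a complex variable. Let $\mathsf A,\mathsf B,\mathsf C,\mathsf D$ be the entries of the monodromy matrix
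\[
\begin{pmatrix}\mathsf A(z)&\mathsf B(z)\\ \mathsf C(z)&\mathsf D(z)\end{pmatrix}=L_N\cdots L_1,\qquad
L_j=\begin{pmatrix}\sh(z+\frac i2\sigma_j^z)&\sh(i)\sigma_j^-\\ \sh(i)\sigma_j^+&\sh(z-\frac i2\sigma_j^z)\end{pmatrix},
\]
each conjugated by $\prod_j\sigma^z_{2j}$ to match the signs in \eqref{eq:TL}. For $y\in\R^n$ with distinct entries, let $\Psi(y)=\prod_j\mathsf B(y_j)|{\uparrow\cdots\uparrow}\rangle$ and $V(y)=\prod_{j<l}|\sh(y_j-y_l)|$. Put
\[
a_\pm(z)=\sh(z\pm\tfrac i2)^N,\qquad \ct=\sh'/\sh,\qquad \mathrm b(z)=\ct(z)-\ct(z+i).
\]
For real $t$ and $m=1,2$ we have
\[
e^{i\theta_m(t)}=\frac{\sh(im/2-t)}{\sh(im/2+t)},\qquad \ct(t-i)-\ct(t+i)=ik(t).
\]
We use the following standard facts; see \cite{KBI93} and \cite[Sections 2.1 and 4]{KKMST09}.

\begin{enumerate}
\item[(B1)] The matrices $\mathsf T(z)=\mathsf A(z)-\mathsf D(z)$ commute with each other and with $\mathsf H$. The global spin flip commutes with $\mathsf H$ and anticommutes with $\mathsf T(z)$. The matrix $S=\mathsf T(\frac i2)/\sh(i)^N$ is real orthogonal, and satisfies $S\mathcal E_jS^{-1}=\mathcal E_{j+1}$ and $S\sigma^z_jS^{-1}=\sigma^z_{j+1}$. Also $2\mathsf D(\frac i2)=(\sigma_1^z-1)\mathsf T(\frac i2)$.

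\item[(B2)] The coefficient of $\Psi(y)$ with down spins at $m_1<\dots<m_n$ has the form $\sum_{\varsigma}A_\varsigma\prod_le^{ip_{\varsigma(l)}m_l}$, where $p_j=\theta_1(y_j)$ and $\varsigma$ runs over permutations. Suppose that
\begin{equation}\label{eq:twisted}
a_+(y_j)Q_y(y_j-i)+\zeta a_-(y_j)Q_y(y_j+i)=0\qquad(1\le j\le n).
\end{equation}
Then $\mathsf A(z)+\zeta\mathsf D(z)$ multiplies $\Psi(y)$ by $[a_+(z)Q_y(z-i)+\zeta a_-(z)Q_y(z+i)]/Q_y(z)$. If $\zeta=-1$, then $\mathsf H$ multiplies $\Psi(y)$ by the \emph{energy} $2\sum_j(\cos p_j+\cos\gamma)$.

\item[(B3)] (Slavnov \cite{Sla89}, Gaudin--Korepin \cite{Kor82}.) If $x\in\R^n$ has distinct entries and solves \eqref{eq:twisted} with $\zeta=-1$, then for real $y$,
\begin{align*}
|\langle\Psi(x),\Psi(y)\rangle|&=\frac{\prod_j|a_-(x_j)|}{V(x)V(y)}\Big|\det\big[a_+(y_l)Q_x(y_l-i)\mathrm b(x_j-y_l)+a_-(y_l)Q_x(y_l+i)\mathrm b(y_l-x_j)\big]_{j,l}\Big|,\\
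\|\Psi(x)\|^2&=\frac{|\det G^+|}{V(x)^2}\prod_j|a_+(x_j)a_-(x_j)Q_x(x_j-i)|.
\end{align*}
\end{enumerate}

For real $t$,
\begin{equation}\label{eq:count}
\frac{a_+(t)Q(t-i)}{a_-(t)Q(t+i)}=(-1)^ne^{-iZ(t)}.
\end{equation}
So if $x$ solves \eqref{eq:bethe}, then both $x$ and $\wt x$ solve \eqref{eq:twisted} with $\zeta=-1$. If the entries are distinct, the two vectors $\Psi(x)$ and $\Psi(\wt x)$ have the same norm and the same energy. Note also that $G^+$ is the Jacobian of $x\mapsto(Z(x_j))_j$.

\subsection{Identification of the Bethe roots}\label{subsec:roots}

We first draw the consequences of admissibility. Let $K=k/2\pi$. The function $\theta'_m/2\pi$ is positive, and its Fourier transform is
\begin{equation}\label{eq:fourier}
\frac{\sinh((\pi/\gamma-m)w/2)}{\sinh(\pi w/2\gamma)},\qquad\text{which equals }e^{-m|w|/2}\text{ at }\gamma=0.
\end{equation}
In particular $k$ is a positive definite function. Put $F=\wt Q/Q$ and $h(t)=-\operatorname{Im}F(t+i)$ for $t\in\R$.

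\begin{lemma}\label{lem:adm}
Let $\gamma\in[0,\pi/2)$ and let $x$ be admissible.
\begin{enumerate}
\item[(a)] We have $r_j>0$, $\ h(t)=\frac12\sum_lr_lk(t-x_l)$, and $Z'(x_j)=2h(x_j)/r_j\ge k(0)$.
\item[(b)] $G^+$ is positive definite, and $G^-$ is positive semidefinite with kernel $\R r$.
\item[(c)] $Z(t)\in2\pi(\Z+\frac n2)$ only if $t$ is one of the $x_j$.
\item[(d)] $\operatorname{Re}F(t+i)\ge0$ for all $t\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The residues $r_j$ of $F$ are positive by \eqref{eq:interlace}. Partial fractions give
\begin{equation}\label{eq:pf}
F(z)=F(-\infty)+\sum_lr_l\big(\ct(z-x_l)+\gamma\big),
\end{equation}
and hence the formula for $h$. Dividing \eqref{eq:wronsk} by $Q(z+\frac i2)Q(z-\frac i2)$ gives
\begin{equation}\label{eq:Fsum}
F(z+\tfrac i2)+F(z-\tfrac i2)=\frac{2\,\sh(z)^N}{Q(z+\frac i2)Q(z-\frac i2)}.
\end{equation}
Taking $z=t\pm\frac i2$ and using \eqref{eq:count}, we obtain
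\[
(-1)^ne^{-iZ(t)}=\frac{F(t)+F(t+i)}{F(t)+F(t-i)}=1-\frac{2ih(t)}{F(t)+F(t-i)}.
\]
Since $h>0$, this equals $1$ only at the poles of $F$, which is (c). Expanding at $t=x_j$ gives $Z'(x_j)=2h(x_j)/r_j$, which completes (a). The claim on $G^+$ follows. By (a),
\[
\langle\varphi,G^-\varphi\rangle=\tfrac12\sum_{j,l}k(x_j-x_l)\,r_jr_l\,(\varphi_j/r_j-\varphi_l/r_l)^2,
\]
which proves (b).

Finally, $F$ is bounded and holomorphic in the strip $\frac12\le\operatorname{Im}z\le\frac\pi\gamma-\frac12$, which is a half-plane if $\gamma=0$. Its real part is nonnegative on the boundary, by \eqref{eq:Fsum} and periodicity. The maximum principle gives (d).
\end{proof}

\begin{proposition}\label{prop:roots}
For each $\gamma\in(0,\pi/2)$ there is an admissible $x$ such that $\Psi(x)$ and $\Psi(\wt x)$ span $\mathcal U$. They are eigenvectors of $S$, with the eigenvalues $i$ and $-i$ in some order. As $\gamma\to0$, a subsequence of these $x$ converges to a vector that is admissible for $\gamma=0$.
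\end{proposition}

\begin{proof}
\emph{Step 1: the Wronskian.} Suppose that $x$ has distinct entries, solves \eqref{eq:bethe}, has energy $H_{\max}$, and satisfies $\det G^+\ne0$. By (B3), $\Psi(x)$ and $\Psi(\wt x)$ are nonzero vectors of $\mathcal U$. Summing \eqref{eq:bethe} gives $\sum_j\theta_1(x_j)=\pi/2$. So by (B2) their $S$-eigenvalues are $i$ and $-i$ in some order, and they span $\mathcal U$.

The spin flip preserves $\mathcal U$, so $\mathsf T(z)$ has trace zero on $\mathcal U$. Its two eigenvalues there are thus opposite. Let $W(z)$ be the left-hand side of \eqref{eq:wronsk}. By (B2), the vanishing of the trace reads $a_+(z)W(z-\frac i2)=a_-(z)W(z+\frac i2)$.

Hence $W/\sh^N$ has the period $i$, as well as the period $i\pi/\gamma$. Its poles lie in $(i\pi/\gamma)\Z$, a set that is disjoint from its translate by $i$, so it has none. It tends to $2$ as $\operatorname{Re}z\to\pm\infty$. This proves \eqref{eq:wronsk}.

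Call $\gamma$ \emph{good} if there is an admissible $x$ with energy $H_{\max}$. By Step 1 and Lemma~\ref{lem:adm}(b), the first two claims follow once we show that every $\gamma\in(0,\pi/2)$ is good.

\emph{Step 2: $\gamma$ close to $\pi/2$.} Constants in this step may depend on $n$. The map $\theta_1$ is a bijection from $\R$ onto $(\gamma-\pi,\pi-\gamma)$, and $|\theta_2|<\pi-2\gamma$. In the variables $p_j=\theta_1(x_j)$, equation \eqref{eq:bethe} is therefore a fixed point equation for a continuous map with values in the cube
\begin{equation}\label{eq:cube}
|p_j|\le\pi-\gamma-(\pi-2\gamma)/N\qquad(1\le j\le n).
\end{equation}
Brouwer's theorem gives a solution, and $p_j\to\frac\pi n(j-\frac n2)$ as $\gamma\to\pi/2$. Thus the $x_j$ are increasing, $\wt x_j<x_j$, and $x_1,\dots,x_{n-1}$ stay bounded.

Subtracting two of the equations \eqref{eq:bethe}, and using that $\theta_1$ and $\theta_2$ are odd, gives
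\begin{equation}\label{eq:shift}
Z(\wt x_{j+1})-Z(x_j)=\sum_l\big[\theta_2(\wt x_{j+1}-\wt x_l)-\theta_2(\wt x_{j+1}-x_l)\big]\qquad(1\le j<n).
\end{equation}
The right-hand side is positive. We have
\[
k(t)=\frac{\gamma\sin2\gamma}{\sinh^2\gamma t+\sin^2\gamma},\qquad \theta_1'(t)=\frac{\gamma\sin\gamma}{\sinh^2\gamma t+\sin^2(\gamma/2)}.
\]
So $k\to0$ uniformly, and $Z$ is increasing on any fixed bounded interval for $\gamma$ near $\pi/2$. This gives $x_j<\wt x_{j+1}$, and hence \eqref{eq:interlace}. For $j\ne l$, at least one of $x_j,x_l$ is bounded, so $k(x_j-x_l)=o(\theta_1'(x_j))$. Hence $G^+$ is strictly diagonally dominant, and $\Psi(x)\ne0$.

At $\gamma=\pi/2$, the matrix $\mathsf H$ describes $n$ free fermions with momenta $p\in\frac\pi n(\Z+\frac n2)$ and energies $2\cos p$. Its largest eigenvalue is obtained by filling the $n-1$ momenta in $(-\frac\pi2,\frac\pi2)$ and one of $\pm\frac\pi2$. This eigenvalue has multiplicity two, and the energy of $x$ converges to it. By Lemma~\ref{lem:double}, the energy equals $H_{\max}$ for $\gamma$ near $\pi/2$. Step 1 now shows that such $\gamma$ are good.

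\emph{Step 3: continuation.} Let $\gamma$ be good. Since $G^+$ is invertible, the implicit function theorem continues $x$ to nearby parameters, and \eqref{eq:interlace} persists. The energy remains an eigenvalue of $\mathsf H$ by (B2) and (B3). It remains $H_{\max}$ because the multiplicity of $H_{\max}$ is constant. By Step 1, the good set is open.

By \eqref{eq:cube}, solutions of \eqref{eq:bethe} stay bounded while $\gamma$ stays away from $\pi/2$, including as $\gamma\to0$. Equations \eqref{eq:bethe} and \eqref{eq:wronsk}, and the value of the energy, pass to limits. The inequalities \eqref{eq:interlace} stay strict, since a common real zero $t$ of $Q$ and $\wt Q$ would contradict \eqref{eq:wronsk} at $z=t+\frac i2$. So the good set is closed in $(0,\pi/2)$, and it is the whole interval. The same argument proves the claim as $\gamma\to0$.
\end{proof}

\subsection{The spin form factor}\label{subsec:ff}

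Fix $x$ as in Proposition~\ref{prop:roots}, and let $\psi_+=\Psi(x)/\|\Psi(x)\|$ and $\psi_-=\overline{\psi_+}$. Since $\mathsf H$ and $S$ are real, $\psi_-$ is proportional to $\Psi(\wt x)$, and $(\psi_+,\psi_-)$ is an orthonormal basis of $\mathcal U$. Put
\[
\mathsf m=|\langle\psi_-,\sigma_1^z\psi_+\rangle|,\qquad \Sigma=2\gamma\sum_jx_j .
\]
We have $F(\pm\infty)=e^{\pm\Sigma}$, so \eqref{eq:pf} gives $\sinh\Sigma=\gamma\sum_jr_j>0$.

\begin{lemma}\label{lem:spin}
We have $|\mathsf e_1-\mathsf e_2|=2\,\mathsf m\sin\gamma/\sinh\Sigma$.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto $\mathcal U$. It is the limit of $e^{t(\mathsf H-H_{\max})}$ as $t\to\infty$, so $P\mathcal I=\mathcal I\,vv^*$ on $\mathcal V_0$. Hence $\mathsf u=P\mathcal I\mathsf p_0$ is a positive multiple of $\mathcal Iv$, and $P\mathcal E_j\mathsf u=\mathsf e_j\mathsf u$. Moreover $\mathsf u\ne0$, because $E_1E_3\cdots E_{N-1}v$ is a positive multiple of $\mathsf p_0$ and $\mathcal I\mathsf p_0\ne0$.

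Write $\mathsf u=b_+\psi_++b_-\psi_-$, so that $b_\pm=\langle\psi_\pm,\mathcal I\mathsf p_0\rangle$. The vector $\mathcal I\mathsf p_0$ has exactly one down spin in each pair $\{2l-1,2l\}$. As observed in \cite{Poz14}, its overlap with a sum of plane waves then factorizes. With $p_j=\theta_1(x_j)$, (B2) gives
\[
|b_\pm|=|\psi_+(1,3,\dots,N-1)|\prod_j2\cos\frac{p_j\mp\gamma}{2}.
\]
Since $\tan\frac{p_j}2\tan\frac\gamma2=\tanh\gamma x_j$, both coefficients are nonzero and $|b_+/b_-|=e^{\Sigma}$.

Let $X=P(\mathcal E_1-\mathcal E_2)P$. On $\mathcal U$ we have $S^2=-1$, so $SXS^{-1}=-X$, and $X$ is off-diagonal in the basis $\psi_\pm$. The equation $X\mathsf u=(\mathsf e_1-\mathsf e_2)\mathsf u$ gives $X_{+-}=(\mathsf e_1-\mathsf e_2)b_+/b_-$ and $X_{-+}=(\mathsf e_1-\mathsf e_2)b_-/b_+$. Therefore
\[
|X_{+-}-\overline{X_{-+}}|=2|\mathsf e_1-\mathsf e_2|\sinh\Sigma.
\]
On the other hand, \eqref{eq:TL} gives $X-X^\dagger=i\sin\gamma\,P(\sigma_1^z-2\sigma_2^z+\sigma_3^z)P$. By (B1), $\langle\psi_+,\sigma_j^z\psi_-\rangle$ alternates in sign with $j$. So the same quantity equals $4\mathsf m\sin\gamma$.
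\end{proof}

\begin{lemma}\label{lem:ff}
We have $\displaystyle\mathsf m=4\Big(\sum_jr_j\Big)\frac{\det G^-_\circ}{r_n^2\det G^+}$.
\end{lemma}

\begin{proof}
Let $\zeta\to-1$ along the unit circle, and put $\eta=-1/\zeta$. By \eqref{eq:count} and the invertibility of $G^+$, there is a real solution $y=y(\zeta)$ of \eqref{eq:twisted} that tends to $x$. By (B1) and (B2), $\Psi(y)$ is an eigenvector of $S+\frac{\zeta+1}2(\sigma^z_1-1)S$. Take the scalar product of the eigenvalue equation with $\Psi(\wt x)$, whose $S$-eigenvalue is opposite to that of $\Psi(x)$. This yields
\[
\mathsf m=4\lim_{\zeta\to-1}\frac{|\langle\Psi(\wt x),\Psi(y)\rangle|}{|\eta-1|\,\|\Psi(x)\|^2}.
\]
Let $F_y=\wt Q/Q_y$. Apply (B3) to $\wt x$, and eliminate $a_-(y_l)$ using \eqref{eq:twisted}. The prefactors cancel in the limit, and we get
\begin{equation}\label{eq:mlim}
\mathsf m=\frac4{\det G^+}\lim_{\zeta\to-1}\frac{|\det\Omega|}{|\eta-1|},\qquad \Omega_{jl}=F_y(y_l-i)\,\mathrm b(\wt x_j-y_l)+\eta F_y(y_l+i)\,\mathrm b(y_l-\wt x_j).
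\end{equation}

Let $r_l^y$ be the residue of $F_y$ at $y_l$, and let $\wt r_j$ be the residue of $1/F_y$ at $\wt x_j$. Put $\mathrm g(z)=\ct(z)+\gamma=e^{\gamma z}/\sh(z)$ and $C_{mj}=\wt r_j\,\mathrm g(\wt x_j-y_m)$. Cauchy's determinant formula gives
\[
|\det C|=F_y(-\infty)\,V(y)/V(\wt x),
\]
and $V(y)/V(\wt x)\to1$.

The functions $\mathrm g(z-y_m)\,\mathrm b(\pm(z-y_l))/F_y(z)$ are periodic and vanish as $\operatorname{Re}z\to\pm\infty$. So their residues over a period sum to zero. Their poles are the $\wt x_j$, the point $y_l\mp i$, and also $y_l$ if $m=l$. Hence
\[
\sum_jC_{mj}\,\mathrm b\big({\pm}(\wt x_j-y_l)\big)=\mp\frac{\delta_{ml}}{r^y_l}\pm\frac{\mathrm g(y_l-y_m\mp i)}{F_y(y_l\mp i)}.
\]
The matrix $Y=C\Omega$ is therefore
\[
Y_{ml}=\delta_{ml}\,\frac{\eta F_y(y_l+i)-F_y(y_l-i)}{r^y_l}+\mathrm g(y_l-y_m-i)-\eta\,\mathrm g(y_l-y_m+i).
\]
By Lemma~\ref{lem:adm}(a), $Y\to-iG^-$. By \eqref{eq:pf} applied to $F_y$,
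\[
\sum_mr^y_mY_{ml}=(\eta-1)F_y(-\infty)\qquad\text{for every }l.
\]
Consequently $|\det\Omega|/|\eta-1|$ tends to $r_n^{-1}$ times the absolute value of the determinant of $G^-$ with its last row replaced by ones. By Lemma~\ref{lem:adm}(b), the adjugate of $G^-$ is $r_n^{-2}(\det G^-_\circ)\,rr^{\mathsf T}$. That determinant thus equals $r_n^{-1}(\det G_\circ^-)\sum_jr_j$. Substituting in \eqref{eq:mlim} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
For $q\in(0,4)$, Lemmas~\ref{lem:loop}, \ref{lem:spin} and~\ref{lem:ff} give \eqref{eq:formula} for $|\Dc(n)|$. The right-hand side is positive by Lemma~\ref{lem:adm}(b). So $\Dc(n)$ is continuous in $q$ and never zero. It is nonnegative for $q>1$, by \eqref{eq:half} and FKG, so it is positive throughout. For $q=4$, let $\gamma\to0$ along the subsequence of Proposition~\ref{prop:roots}.
\end{proof}

\section{Derivation of the cylinder mixing rate}\label{sec:asymp}

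Fix $\gamma\in[0,\pi/2)$, let $n$ be large, and let $x$ be admissible. Put
\[
\lambda=\tfrac1\pi\log N,\qquad \dep(t)=(\lambda-|t|)_+,\qquad J=[x_1,x_n],\qquad g_j=x_{j+1}-x_j,\qquad m_j=\frac{2\pi}{Z'(x_j)}.
\]
We consider the measures $\mu=\sum_{j\le n}m_j\delta_{x_j}$ and $\mu^\circ=\sum_{j<n}m_j\delta_{x_j}$, and Lebesgue measure $\mu^J$ on $J$. For such a measure $\vartheta$, let $\mathcal D_\pm(\vartheta)$ be the Fredholm determinant $\det(1\pm K)$ of the kernel $K(s-t)$ on $L^2(\vartheta)$. Dividing the columns of $G^\pm$ by $Z'(x_j)$ gives
\begin{equation}\label{eq:ratio}
\frac{\det G^-_\circ}{r_n^2\det G^+}=\frac{m_n}{2\pi r_n^2}\cdot\frac{\mathcal D_-(\mu^\circ)}{\mathcal D_+(\mu)}.
\end{equation}
We estimate the roots in Section~\ref{subsec:spacing}, the residue $r_n$ in Section~\ref{subsec:residue}, and the determinants in Sections~\ref{subsec:det} and~\ref{subsec:WH}.

\subsection{Spacing of the roots}\label{subsec:spacing}

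Define $\rho$ by $\rho+K*\rho=K$. By \eqref{eq:fourier},
\[
\widehat\rho(w)=\frac{\sinh((\pi/\gamma-2)w/2)}{\sinh((\pi/\gamma-1)w/2)}\cdot\frac1{2\cosh(w/2)}.
\]
The first factor is of the form \eqref{eq:fourier}, so it is the transform of a positive integrable function. The second is the transform of $1/(2\cosh\pi t)$. Hence $\rho>0$, the derivatives of $\rho$ are integrable, and $\int\rho=1-\kappa/8\le\frac12$. If $\gamma>0$, then $K$ and $\rho$ decay exponentially.

\begin{lemma}\label{lem:spacing}
We have $x_1=-\lambda+O(1)$, $\ x_n=\lambda+O(1)$ and $m_n\asymp1$. For $j<n$,
\[
m_j\asymp g_j\asymp e^{-\pi\dep(x_j)},\qquad m_j=g_j+O(g_j^2),\qquad |Z'|+|Z''|\le C/g_j\ \text{ on }[x_j,x_{j+1}].
\]
In particular,
\begin{equation}\label{eq:summable}
\sum_{j<n}g_j^2\,(1+\dep(x_j))^2\le C.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(t)=Z(t)-\pi\sum_j\operatorname{sgn}(t-x_j)$. By \eqref{eq:bethe} and Lemma~\ref{lem:adm}(a),(c), we have $0\le\chi\le2\pi$. Since $\theta_2=\pi K*\operatorname{sgn}$, the definition of $Z$ reads $Z+K*Z=N\theta_1+K*\chi$. Solving this with \eqref{eq:fourier} gives
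\begin{equation}\label{eq:Z}
Z=NZ_0+\rho*\chi,\qquad Z_0(t)=\tfrac\pi2-2\arctan e^{-\pi t}.
\end{equation}
So $Z-NZ_0$ and its first two derivatives are bounded. Since $NZ_0'(t)\asymp e^{\pi(\lambda-|t|)}$, we get $|Z'|+|Z''|\le Ce^{\pi\dep}$ everywhere. We also get $Z'\ge ce^{\pi\dep}$ wherever $\dep\ge C_0$, for a large constant $C_0$.

We next locate the extreme roots. At $x_1$ we have $Z=2\pi-n\pi$ and $\rho*\chi\le\pi$. Hence $\pi\le NZ_0(x_1)+n\pi\le2e^{\pi(\lambda+x_1)}$, so $x_1\ge-\lambda$.

Suppose that $x_n\ge\lambda$. Then $Z'$ is bounded near $x_n$, so $\chi\ge\pi$ on $(x_n-c,x_n)$. Since $Z(x_n)=n\pi$,
\[
\pi\int_0^c\rho\le\rho*\chi(x_n)=n\pi-NZ_0(x_n)\le2e^{\pi(\lambda-x_n)}.
\]
Hence $x_n\le\lambda+C$.

On $\{\dep\ge C_0\}$, Lemma~\ref{lem:adm}(c) shows that roots occur at spacing of order $e^{-\pi\dep}$. There Taylor's formula gives $2\pi=Z'(x_j)g_j+O(g_j)$, which is the estimate on $m_j$. The other roots lie in two intervals of bounded length on which $|Z'|\le C$. For these roots $g_j\asymp1$, and $m_j\asymp1$ because $Z'(x_j)\ge k(0)$. Finally, the sum in \eqref{eq:summable} is at most $C\int_J(1+\dep)^2e^{-\pi\dep}\le C$.
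\end{proof}

\subsection{Size of the residues}\label{subsec:residue}

\begin{lemma}\label{lem:h}
For $t\in J$,
\[
h(t)\asymp e^{\gamma\kappa t/4}\quad\text{if }\gamma>0,\qquad\qquad h(t)\asymp\Big(\frac{1+t-x_1}{1+x_n-t}\Big)^{1/2}\quad\text{if }\gamma=0.
\]
In particular $r_n^2\asymp N^{2\gamma/(\pi-\gamma)}$ if $\gamma>0$, and $r_n^2\asymp\log N$ if $\gamma=0$.
\end{lemma}

\begin{proof}
Let $I=\bigcup_j(\wt x_j,x_j)$, $\ u=K*\1_I$ and $\ell(t)=\operatorname{Re}\ct(t+i)$. We have $\ct(t+i)=\ell(t)-i\pi K(t)$ and $F(t+i)=\exp\int_I\ct(t+i-s)\dd s$. Hence
\begin{equation}\label{eq:hform}
h=e^{\ell*\1_I}\sin(\pi u).
\end{equation}

We first show that $u$ stays away from $0$ and $1$ on $J$. Since $0<u<1$, Lemma~\ref{lem:adm}(d) gives $u\le\frac12$. Equation \eqref{eq:shift} reads
\begin{equation}\label{eq:shift2}
Z(\wt x_{j+1})-Z(x_j)=2\pi u(\wt x_{j+1}).
\end{equation}
So $Z(x_{j+1})-Z(\wt x_{j+1})\ge\pi$. By Lemma~\ref{lem:spacing}, $I$ covers a fraction at least $c$ of every interval $[x_j,x_{j+1}]$. These intervals have bounded length, so $c\le u\le\frac12$ on $J$.

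It remains to estimate $\ell*\1_I$. Let $\mathcal R=\1_I+u-\1_J$. The function $u$ is uniformly Lipschitz, so \eqref{eq:shift2} and Taylor's formula give $\wt x_{j+1}-x_j=g_ju(x_j)+O(g_j^2)$. Thus $\int_{x_j}^{x_{j+1}}\mathcal R=O(g_j^2)$. By \eqref{eq:summable}, for every $C^1$ function $\varphi$,
\begin{equation}\label{eq:weak}
\Big|\int_J\varphi\,\mathcal R\Big|\le C\big(\|\varphi\|_\infty+\|\varphi'\|_\infty\big).
\end{equation}
The set $I$ lies within a bounded distance of $J$. So at a point at distance $d>0$ from $J$, we have $|\mathcal R|\le Ce^{-cd}$ if $\gamma>0$, and $|\mathcal R|\le C/(1+d)$ if $\gamma=0$.

Inverting $\1_I+K*\1_I=\1_J+\mathcal R$ gives $\ell*\1_I=\ell_1*(\1_J+\mathcal R)$, where $\ell_1=\ell-\rho*\ell$. Both $\ell_1$ and $\ell_1'$ are bounded. If $\gamma>0$, then $\ell(t)\to\pm\gamma$ exponentially fast as $t\to\pm\infty$, and so
\[
\ell_1(t)=\tfrac{\gamma\kappa}8\operatorname{sgn}t+O(e^{-c|t|}).
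\]
If $\gamma=0$, then $\ell(t)=\int_0^\infty e^{-w}\sin(wt)\dd w$, and so
\[
\ell_1(t)=\int_0^\infty\frac{\sin wt}{1+e^w}\dd w=\frac1{2t}+O(t^{-2})\qquad\text{as }|t|\to\infty.
\]
In both cases, \eqref{eq:weak} and the bounds outside $J$ give $\ell_1*\mathcal R=O(1)$ on $J$. Integrating $\ell_1$ over $J$, we find that $\ell*\1_I(t)$ equals $\frac{\gamma\kappa}4t+O(1)$ in the first case, and $\frac12\log\frac{1+t-x_1}{1+x_n-t}+O(1)$ in the second.

Now apply \eqref{eq:hform}. The last claim follows from $r_n=m_nh(x_n)/\pi$ and Lemma~\ref{lem:spacing}.
\end{proof}

\subsection{Comparison with Wiener--Hopf determinants}\label{subsec:det}

Let $\mathcal X$ be the Hilbert space of real functions with norm $\|\varphi\|^2=\frac1{2\pi}\int|\widehat\varphi|^2/\widehat K$. Its reproducing kernel is $K_t=K(\cdot-t)$, and $|\varphi(t)|+|\varphi'(t)|\le C\|\varphi\|$. The operator $\mathcal K_\vartheta\varphi=K*(\varphi\vartheta)$ on $\mathcal X$ is nonnegative and trace class, and $\mathcal D_\pm(\vartheta)=\det(1\pm\mathcal K_\vartheta)$. The quadratic form of $1\pm\mathcal K_\vartheta$ is
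\[
\mathcal Q^\pm_\vartheta(\varphi)=\|\varphi\|^2\pm\int\varphi^2\dd\vartheta.
\]

\begin{lemma}\label{lem:coercive}
For $\vartheta\in\{\mu^\circ,\mu^J\}$, the forms $\mathcal Q_\vartheta^\pm$ are positive definite, and for $t\in J$,
\[
\varphi(t)^2+\varphi'(t)^2\le C(1+\dep(t))^2\,\mathcal Q_\vartheta^\pm(\varphi).
\]
\end{lemma}

\begin{proof}
The claim is clear for $\mathcal Q^+_\vartheta$. Since $\widehat K(w)\le e^{-|w|}$,
\[
\mathcal Q^-_{\mu^J}(\varphi)\ge c\int_\R\big((\varphi')^2+(\varphi'')^2\big)+\int_{\R\setminus J}\varphi^2 .
\]
This bounds $\varphi'$ everywhere. It also bounds $\varphi$ at some point within distance $1$ of each end of $J$. Integrating $\varphi'$ from there proves the claim for $\mu^J$.

Now let $\mathcal Q=\mathcal Q^-_{\mu^\circ}(\varphi)$ and $\psi=\varphi/h$. Lemma~\ref{lem:adm}(a) says that $h=K*(h\mu)$. Expanding the squares gives
\begin{equation}\label{eq:gs}
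\mathcal Q=\|\varphi-\mathcal K_\mu\varphi\|^2+\frac12\iint K(s-t)h(s)h(t)\big(\psi(s)-\psi(t)\big)^2\mu(\mathrm ds)\mu(\mathrm dt)+m_n\varphi(x_n)^2.
\end{equation}
This shows that the form is positive definite.

Split $[x_1,x_n)$ into consecutive intervals $B_1,\dots,B_p$, and put $B_{p+1}=\{x_n\}$. If $\gamma>0$, take intervals of length of order $1$. If $\gamma=0$, let the lengths double from both ends of $J$ towards the middle, up to bounded factors. Take the shortest length to be a large constant, so that $\mu(B_a)\asymp|B_a|$ for $a\le p$. In both cases,
\[
K(s-t)\ge\frac c{\mu(B_a)\mu(B_{a+1})}\qquad\text{for }s\in B_a,\ t\in B_{a+1}.
\]
By Lemma~\ref{lem:h}, $h$ is comparable to a constant $h_a$ on $B_a$. These constants grow geometrically, in the sense that $h_{a+1}\asymp h_a$ and $\sum_{b\ge a}1/h_b\le C/h_a$.

Let $\alpha_a$ be the root mean square of $\psi$ on $B_a$ with respect to $\mu$. By \eqref{eq:gs} and the triangle inequality in $L^2(B_a\times B_{a+1})$,
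\[
|\alpha_a-\alpha_{a+1}|\le C\sqrt{\mathcal Q}/h_a,\qquad \alpha_{p+1}\le C\sqrt{\mathcal Q}/h_{p+1}.
\]
Summing gives $\alpha_a\le C\sqrt{\mathcal Q}/h_a$, and hence $\int_{B_a}|\varphi|\dd\mu\le C\mu(B_a)\sqrt{\mathcal Q}$. Since $|K'|\le CK$,
\[
|\mathcal K_\mu\varphi(t)|+|(\mathcal K_\mu\varphi)'(t)|\le C\sqrt{\mathcal Q}\sum_a\mu(B_a)\sup_{s\in B_a}K(t-s)\le C(1+\dep(t))\sqrt{\mathcal Q}.
\]
Here the interval containing $t$ and its neighbours contribute $O(1+\dep(t))$ to the sum, and the others contribute $O(1)$. The first term of \eqref{eq:gs} bounds $\varphi-\mathcal K_\mu\varphi$ and its derivative by $C\sqrt{\mathcal Q}$. This completes the proof.
\end{proof}

\begin{proposition}\label{prop:det}
We have $\mathcal D_-(\mu^\circ)\asymp\mathcal D_-(\mu^J)$ and $\mathcal D_+(\mu)\asymp\mathcal D_+(\mu^J)$.
\end{proposition}

\begin{proof}
Let $\vartheta,\vartheta'$ be the measures $\mu^\circ,\mu^J$ in either order, and let $\Gamma(t)=\langle K_t,(1\pm\mathcal K_\vartheta)^{-1}K_t\rangle$. Concavity of $\log\det$ gives
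\[
\log\mathcal D_\pm(\vartheta')-\log\mathcal D_\pm(\vartheta)\le\pm\int\Gamma\dd(\vartheta'-\vartheta).
\]
We have $\Gamma(t)=\sup\{\varphi(t)^2:\mathcal Q^\pm_\vartheta(\varphi)\le1\}$, and the same formula holds with $\partial_tK_t$ and $\varphi'(t)$ in place of $K_t$ and $\varphi(t)$. So Lemma~\ref{lem:coercive} and the Cauchy--Schwarz inequality give $|\Gamma|+|\Gamma'|\le C(1+\dep)^2$ on $J$. By Lemma~\ref{lem:spacing},
\[
\Big|\int\Gamma\dd(\mu^\circ-\mu^J)\Big|\le\sum_{j<n}\Big|m_j\Gamma(x_j)-\int_{x_j}^{x_{j+1}}\Gamma\Big|\le C\sum_{j<n}g_j^2(1+\dep(x_j))^2\le C.
\]
Hence $\mathcal D_\pm(\mu^\circ)\asymp\mathcal D_\pm(\mu^J)$. Adding the atom at $x_n$ multiplies $\mathcal D_+$ by a factor between $1$ and $1+m_nK(0)\le2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cyl} for $q<4$}\label{subsec:WH}

We expand the Wiener--Hopf determinants as in Kac \cite{Kac54}. Let $P_m$ be the measure on closed paths $0=t_0,t_1,\dots,t_m=0$ with density $\prod_{j=1}^mK(t_j-t_{j-1})$. Its total mass is $\frac1{2\pi}\int\widehat K^m$. Write $\rg=\max_jt_j-\min_jt_j$.

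The trace of the $m$-th power of $K$ on $L^2(J)$ is $P_m[(|J|-\rg)_+]$, and this operator has norm less than $1$ by Lemma~\ref{lem:coercive}. Therefore
\begin{equation}\label{eq:kac}
\log\mathcal D_\pm(\mu^J)=\frac{|J|}{2\pi}\int\log(1\pm\widehat K)+\mathcal S_\pm,\qquad \mathcal S_\pm=\sum_{m\ge1}\frac{(\mp1)^m}{m}P_m[\min(\rg,|J|)].
\end{equation}
By \eqref{eq:fourier},
\[
\frac{1-\widehat K(w)}{1+\widehat K(w)}=\frac{\tanh(|w|/2)}{\tanh((\pi/\gamma-1)|w|/2)},
\]
where the denominator is $1$ if $\gamma=0$. We have $\int_\R\log\tanh(a|w|)\dd w=-\pi^2/(4a)$ and $|J|=\frac2\pi\log N+O(1)$. Combining Theorem~\ref{thm:formula}, \eqref{eq:ratio}, Proposition~\ref{prop:det} and \eqref{eq:kac}, we obtain for every $\gamma\in[0,\pi/2)$
\begin{equation}\label{eq:final}
\Dc(n)\asymp r_n^{-2}\;N^{-\frac{\pi-2\gamma}{2(\pi-\gamma)}}\;e^{\mathcal S_--\mathcal S_+}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cyl} for $q<4$]
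For $\gamma>0$ we have $\|K\|_1=1-2\gamma/\pi<1$. For $m\ge2$,
\[
P_m[\rg]\le m\int|t|\,K(t)\,K^{*(m-1)}(t)\dd t\le Cm\|K\|_1^{m-2},
\]
while $P_1[\rg]=0$. So $\mathcal S_\pm=O(1)$. By Lemma~\ref{lem:h} and \eqref{eq:final}, $\Dc(n)$ is of order $N^{-\iota}$ for large $n$, with
\[
\iota=\frac{2\gamma}{\pi-\gamma}+\frac{\pi-2\gamma}{2(\pi-\gamma)}=\frac{\pi+2\gamma}{2(\pi-\gamma)}=\frac{3\kappa}8-1.
\]
The remaining values of $n$ are covered by the positivity in Theorem~\ref{thm:formula}.
\end{proof}

\section{The logarithmic correction at $q=4$}\label{sec:four}

Let $\gamma=0$. Everything up to \eqref{eq:final} applies, and it remains to estimate $\mathcal S_\pm$. Now $K^{*j}(t)=\frac{j}{\pi(j^2+t^2)}$ is the law of a Cauchy random walk after $j$ steps, and $P_m$ has mass $1/(\pi m)$.

\begin{lemma}\label{lem:four}
For $\gamma=0$ we have $\mathcal S_-=\frac14\log|J|+O(1)$ and $\mathcal S_+=O(1)$.
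\end{lemma}

\begin{proof}
The increments under $P_m$ are exchangeable, so Kac's identity \cite{Kac54} gives $P_m[\max_jt_j]=\sum_{j<m}\frac1jP_m[(t_j)_+]$. With $l=m-j$,
\[
P_m[(t_j)_+]=\int_0^\infty t\,K^{*j}(t)K^{*l}(t)\dd t=\frac{jl}{\pi^2}\cdot\frac{\log(j/l)}{j^2-l^2},
\]
interpreted by continuity when $j=l$. Symmetrizing in $j$ and $l$, we get for $m\ge2$
\[
P_m[\rg]=\frac1{\pi^2}\sum_{j=1}^{m-1}\frac{\log(j/(m-j))}{2j-m}=\frac1{\pi^2}\int_0^1\frac{\log(s/(1-s))}{2s-1}\dd s+O\Big(\frac{\log m}m\Big)=\frac14+O\Big(\frac{\log m}m\Big).
\]

Next we control the truncation at $|J|$. If $\rg>y$, then the path leaves $[-y/2,y/2]$ before time $m$. By L\'evy's maximal inequality, the unconditioned walk does so with probability at most $Cm/y$. From the exit point, the density of returning to $0$ at time $m$ is at most $Cm/y^2$. Hence $P_m[\rg>y]\le Cm^2/y^3$, and $P_m[(\rg-|J|)_+]\le Cm^2/|J|^2$.

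Removing the truncation from the terms $m\le|J|$ of $\mathcal S_\pm$ therefore costs $O(1)$. The terms $m>|J|$ contribute at most $\sum_{m>|J|}|J|/(\pi m^2)=O(1)$. It follows that
\[
\mathcal S_\pm=\sum_{m\le|J|}\frac{(\mp1)^m}{4m}+O(1),
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl} for $q=4$]
By \eqref{eq:final} and Lemmas~\ref{lem:h} and~\ref{lem:four}, for large $n$,
\[
\Dc(n)\asymp(\log N)^{-1}\,N^{-1/2}\,(\log N)^{1/4}\asymp n^{-1/2}(\log n)^{-3/4}.
\]
The remaining values of $n$ are again covered by Theorem~\ref{thm:formula}.
\end{proof}

\end{document}
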